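# Arnold diffusion for generic real-analytic perturbations of convex integrable Hamiltonians

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Arnold's diffusion conjecture for convex integrable Hamiltonians in the real-analytic category, in every number of degrees of freedom greater than two. For a Baire-generic analytic perturbation $f$, and for every sufficiently small $\varepsilon>0$, the system $h+\varepsilon f$ has orbits connecting prescribed open sets of actions.

## 1. Results

Arnold [1, 2] conjectured that, for a typical small perturbation of an integrable system with at least three degrees of freedom, there are orbits joining neighbourhoods of any two unperturbed tori in the same component of an energy level. The best previous results are of three kinds.

* **Analytic examples.** Arnold [1], Lochak–Marco [18], Bourgain–Kaloshin [8] and Bounemoura [7], among others, obtain drift for specially built perturbations.
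* **Smooth genericity.** Following Mather's programme, generic diffusion for convex systems was proved by Cheng [10] and Kaloshin–Zhang [17] in the lowest dimension. In arbitrary dimension, Bernard–Kaloshin–Zhang [6] obtained local drift and Cheng–Xue [11] global drift. These are $C^r$ results and use compactly supported perturbations. The theorem of [11] gives a residual set of small $\varepsilon$ for each $f$ in an open dense set.
* **Analytic genericity in the presence of hyperbolicity.** Gelfreich–Turaev [16], Chen–de la Llave [9] and Delshams–Zhang [13] treat *a priori* chaotic or unstable systems. Fayad–Paradela–Saprykina–Seara [15] use these methods to approximate analytic integrable systems by particular diffusing ones.

Generic diffusion for analytic perturbations of integrable systems is described in [13] as wide open. We prove it for convex $h$.

Fix an open ball $B$ in action space and a width $\sigma>0$. Let $\mathscr X$ be the Banach space of real functions of the angles (including time, if present) and of the actions in $B$ that extend holomorphically to the complex $\sigma$-neighbourhood and continuously to its closure. Write $\mathbb T=\mathbb R/\mathbb Z$.

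**Theorem A (time-periodic systems).** *Let $n\ge2$, and let $h$ be smooth near $\overline B\subset\mathbb R^n$ with positive definite Hessian. Every $f$ in a residual subset of $\mathscr X$ has the following property. Let $D\subset B$ be open and connected, and let $U_1,\dots,U_m\subset D$ be nonempty open sets. Then for every sufficiently small $\varepsilon>0$, the Hamiltonian*
$$h(p)+\varepsilon f(\theta,p,t),\qquad(\theta,t)\in\mathbb T^{n+1},$$
*has an orbit segment whose action stays in $D$ and visits $U_1,\dots,U_m$ in this order.*

**Theorem B (autonomous systems).** *Let $N\ge3$, and let $\mathsf h$ be smooth on $\mathbb R^N$ with positive definite Hessian. Let $\{\mathsf h=E\}\subset B$ be a compact regular level. Every $f$ in a residual subset of $\mathscr X$ has the following property. Let $U_1,\dots,U_m$ be open sets that all meet one hemisphere*
$$\{\mathsf h=E,\ k\cdot\nabla\mathsf h>0\},\qquad k\in\mathbb Z^N\setminus\{0\}.$$
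*Then for every sufficiently small $\varepsilon>0$, the Hamiltonian $\mathsf h(I)+\varepsilon f(\varphi,I)$ has an orbit of energy $E$ whose action visits them in order.*

Any two open sets meeting the level meet a common hemisphere, so Theorem B contains Arnold's statement. In Theorem A, taking the $U_i$ around many points with nonresonant frequencies gives, for each $\delta>0$ and all small $\varepsilon$, an orbit that is $\delta$-dense in $\mathbb T^n\times B\times\mathbb T$. Genericity is meant in the sense of Baire, and no estimate of the diffusion time is claimed.

We use only four properties of $\mathscr X$. It is separable. It embeds continuously in $C^3$. *Polynomials* (trigonometric in the angles, algebraic in the actions) are dense in it. A Fourier monomial of degree $k$ has norm at most $Ce^{Ck}$. The theorems therefore also hold in $C^r$, $3\le r<\infty$, where the conclusion for *every* small $\varepsilon$ appears to be new as well.

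**Plan.** Section 3 recalls, with proof, that diffusion follows if the minimal heteroclinic orbits form totally disconnected sets. Sections 4 and 5 prove this property for generic analytic perturbations whenever the Aubry set has a certain order structure. A continuum of heteroclinics produces many almost minimizing curves, and a convexity estimate shows that this has probability zero. No splitting of separatrices is computed. Sections 6–8 produce the order structure along a connected set of cohomology classes, for an open dense set of $f$ and all small $\varepsilon$.

Throughout, $C$ and $\kappa$ are positive constants that may change from line to line. A *continuum* is a compact connected set with more than one point. Each of its points lies in arbitrarily small subcontinua.

## 2. Preliminaries

### 2.1 A common form

In Theorem B, a unimodular change of variables makes $k$ a positive multiple of the last basis vector. Put $n=N-1$, $I=(p,I_N)$ and $\varphi=(\theta,t)$. The hemisphere is a graph $I_N=-h(p)$ over a convex open set, with $h''>0$. Over compact subsets the perturbed energy level is a graph $I_N=-H(\theta,p,t)$. Its orbits, parametrized by $t$, are those of $H$.

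In both theorems we thus have
$$H=h(p)+\varepsilon\Psi_{\varepsilon,f}(\theta,p,t),$$
where $\Psi_{\varepsilon,f}\in C^2$ depends continuously on $f$ and on small $\varepsilon\ge0$. In Theorem A, $\Psi_{\varepsilon,f}=f$, and we put $\Xi_0=1$. In Theorem B, $\Psi_{0,f}=\Xi_0(p)f|_{I_N=-h(p)}$, where $\Xi_0=1/\partial_N\mathsf h>0$.

By countability we may fix $k$, a relatively compact connected open set $D$ of values of $p$, and open sets $U_i\subset D$. Away from $\overline D$ we cut off $\Psi$ and extend $h$, so that $H$ is defined for all $p$ and $\partial_p^2H$ lies between two positive constants.

Let $L$ be the Lagrangian. If a function $V(\theta,t)$ is added to $f$, then $L$ depends on $V$ only through its value at $(\theta,t)$, in a $C^2$ way. The weight
$$\Xi=-\partial L/\partial V$$
is positive over $D$. In Theorem A it equals $\varepsilon$ there.

### 2.2 Weak KAM theory

Fix $c\in\mathbb R^n$ and an integer $T\ge1$. Regard $H$ as a $T$-periodic Hamiltonian on the cover $M=\mathbb R^n/2\mathbb Z^n$. *Deck transformations* act on curves by $x(t)\mapsto x(t+i)+k$, with $(k,i)\in\mathbb Z^{n+1}$. With $\alpha$ denoting Mather's function, put
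$$A^N(x,y)=\min\int_0^{NT}\big(L-c\cdot\dot\gamma+\alpha(c)\big)\,dt,\qquad A=A^1,\qquad A^\infty=\liminf_{N}A^N,$$
where $\gamma$ runs from $x$ to $y$. A curve $x(t)$ gives a chain $x_s=x(sT)$.

A continuous $u$ is a *subsolution* if $u(y)-u(x)\le A(x,y)$, and a *solution* if $u=\min_x(u(x)+A(x,\cdot))$. A chain is *calibrated* if equality holds at each step, and it is then interpolated by minimizers. Let $I(u)$ be the set of points on bi-infinite calibrated chains. The Aubry set is $\mathcal A=\{A^\infty(x,x)=0\}$. Its *static classes* are defined by $A^\infty(x,y)+A^\infty(y,x)=0$.

We use the following standard facts; see [3, Part I], [14], [20], and [21] for (W6).

* **(W1)** The $A^N$ are continuous in $c$ and equi-semiconcave for bounded $c$. The kernels $\min_{N_1\le N\le N_2}A^N$ approximate $A^\infty$ uniformly, with $N_1$ arbitrarily large.
* **(W2)** The set $I(u)$ is compact and contains $\mathcal A$. Each of its points lies on a unique calibrated curve, which is an orbit; let $g$ be the time-$T$ map on $I(u)$. On $I(u)$ the differential $du$ exists and is Lipschitz, and uniformly
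$$u(y)=u(x)+du(x)(y-x)+O(|y-x|^2),\qquad x\in I(u).$$
The curves through $\mathcal A$, called *static*, do not depend on $u$ and meet no other calibrated curve. Deck transformations preserve the families of static curves and of calibrated curves.
* **(W3)** Each static class is compact, is invariant, and carries an ergodic minimizing measure. Invariant measures on $I(u)$ are minimizing, and minimizing measures are carried by static curves. Two subsolutions differ by a constant on each class. A nonstatic calibrated curve is heteroclinic between two distinct classes.
* **(W4)** If $v$ is continuous on a compact set $K$, then $\min_{x\in K}(v(x)+A^\infty(x,\cdot))$ is a solution. The functions $-A^\infty(\cdot,y)$ are subsolutions. A solution satisfies $u(y)=\min_x(u(x)+A^\infty(x,y))$. All the minimizers lie in $I(u)$, and at least one lies in $\mathcal A$.
* **(W5)** Suppose there are finitely many static classes. If $x\in S$ and $S'\ne S$, a finite chain of heteroclinics calibrated by $A^\infty(x,\cdot)$ leads from $S$ to $S'$.
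* **(W6)** Some subsolution $u_*$ satisfies $u_*(y)-u_*(x)<A(x,y)$ unless $x\in\mathcal A$ and $y=g(x)$.

For autonomous systems $T$ may be any positive number. The static classes then do not depend on $T$ and are connected.

Every minimizer of duration at least $\varepsilon^{-1/2}$ satisfies
$$|p-c|\le C_0\sqrt\varepsilon. \tag{2.1}$$
Indeed, on a time interval of length $\varepsilon^{-1/2}$, comparison with a straight segment gives $\int|\dot\gamma-\nabla h(c)|^2\le C\sqrt\varepsilon$, while $|\dot p|\le C\varepsilon$. We only consider classes in
$$D_\varepsilon=\{c\in D:\operatorname{dist}(c,\partial D)>C_0\sqrt\varepsilon\}.$$

## 3. From heteroclinics to diffusion

Call $c\in D_\varepsilon$ *passable* if, for some $T$, there are finitely many static classes, at least two, and $I(u)\setminus\mathcal A$ contains no continuum for any solution $u$. The next result is a version of the mechanism of Mather [20], Cheng–Yan [12] and Bernard [3]. The proof follows Bernard's method.

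**Proposition 1.** *Let $\mathcal K$ be a connected set of passable classes. Suppose it contains points $c_i$ whose closed $C_0\sqrt\varepsilon$-neighbourhoods lie in $U_i$. Then some orbit stays over $D$ and visits $U_1,\dots,U_m$ in order.*

*Proof.* Let $\Omega_i\subset M\times\mathbb R^n$ be the closure of the set of endpoints, at integer times, of orbit segments that stay over $D$ and visit $U_1,\dots,U_i$ in order. Fix $\Omega=\Omega_i$. It is forward invariant along orbit segments of integer duration that stay over $D$.

Write $c+dw\subset\Omega$ if $(x,c+dw(x))\in\Omega$ at every differentiability point. This property passes to uniform limits of equi-semiconcave functions. It also propagates. Suppose $w$ is semiconcave and $c'+dw\subset\Omega$ on an open set $O$. For $N_1$ large, put
$$w'(y)=\min\{w(x)+A^N_{c'}(x,y):x\in\overline O,\ N_1\le N\le N_2\}. \tag{3.1}$$
Then $c'+dw'\subset\Omega$ wherever all minimizers $x$ lie in $O$. Indeed, $w$ is differentiable at such an $x$. The minimizing orbit joins $c'+dw(x)$ to $c'+dw'(y)$ and stays over $D$ by (2.1).

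Let $\mathcal C$ be the set of $c\in D_\varepsilon$ such that $c+dw\subset\Omega$ on all of $M$ for some semiconcave $w$. By (3.1), (W1) and (W4), we can take $w$ to be a solution, for any given $T$. Hence $\mathcal C$ is closed in $D_\varepsilon$. We show that each passable $c\in\mathcal C$ is interior to $\mathcal C$.

Choose $x_S$ in each class $S$ and put $u_S=A^\infty(x_S,\cdot)$. Each solution has the form $u=\min_S(u(x_S)+u_S)$. The relation $u(x_{S'})=u(x_S)+u_S(x_{S'})$ defines a partial order $S\le S'$. Call its minimal elements *sources* of $u$. Near a source $S$, the difference $u-u_S$ is constant.

By passability, the components of $I(u_S)$ that meet $S$ lie in $S$. So $S$ has arbitrarily small neighbourhoods $O$ with $\partial O\cap I(u_S)=\emptyset$. By (W4), the minimum of $u_S+A^\infty(\cdot,y)$ on $\overline O$ equals $u_S(y)$ and is attained only in $O$. Thus (3.1) gives:

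> $(*)$ If $c'$ is close to $c$, $w$ is uniformly close to $u_S$ on $\overline O$, and $c'+dw\subset\Omega$ on $O$, then $c'+dw'\subset\Omega$ on $M$ for some $w'$ close to $u_S$.

Apply $(*)$, with $c'=c$, at a source $S$ of a solution witnessing $c\in\mathcal C$. In the limit we get $c+du_S\subset\Omega$.

By (W5) there is $z\in I(u_S)\setminus\mathcal A$. Choose a neighbourhood $O_1$ of $z$, contained in a small ball, with $\partial O_1\cap I(u_S)=\emptyset$. Put
$$v=\min_{x\in\overline{O_1}}\big(u_S(x)+A^\infty(x,\cdot)\big)\ge u_S.$$
The set of classes on which $v=u_S$ contains the forward limit class of $z$. It is downward closed for the order defined by $v$, so it contains a source $S'$ of $v$. For $y\in S'$ all minimizers lie in $I(u_S)\cap\overline{O_1}\subset O_1$. They therefore lie in $O_1$ for all $y$ near $S'$.

On $O_1$, the function $w(x)=u_S(x)+(c-c')\cdot(x-z)$ satisfies $c'+dw\subset\Omega$. For $c'$ close to $c$, (3.1) transports it to a function close to $v=u_{S'}+\text{const}$ near $S'$. Then $(*)$ gives $c'\in\mathcal C$.

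Consequently $\mathcal C$ contains $\mathcal K$ as soon as it meets $\mathcal K$. For $\Omega_1$ we have $c_1\in\mathcal C$ by (2.1). So a solution at $c_2$ has its graph in $\Omega_1\cap(M\times U_2)\subset\Omega_2$. By induction $\Omega_m\neq\emptyset$. ∎

## 4. Tame classes

We order $\mathbb R^k$ coordinatewise and write $\mathbf 1=(1,\dots,1)$. Two points are *strictly ordered* if one exceeds the other in every coordinate.

**Definition.** The class $c$ is *tame* if, for some $T$, the set $\mathcal A$ is a disjoint union of finitely many nonempty compact *pieces*, at least two. Each piece $\Sigma$ must be a union of static classes and be of one of two types.

* A **well** lies in a ball $O$ such that $A$ is $C^2$ and uniformly convex on $O\times O$.
* An **ordered piece** has a neighbourhood with a smooth chart $\widetilde O/\mathbb Z\mathbf 1$, where $\widetilde O\subset\mathbb R^n$ is open. There are a bounded smooth function $w$ on this neighbourhood, a continuous lift $\tilde g$ of $g$ to the preimage $\widetilde\Sigma$ that commutes with translation by $\mathbf 1$, and neighbourhoods $\mathcal W_0\subset\mathcal W\subset\widetilde O\times\widetilde O$ of the graph of $\tilde g$, invariant under $(\mathbf1,\mathbf1)$, such that:
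  1. $G(X,X')=A(X,X')+w(X)-w(X')$ is $C^2$ on $\mathcal W$, with bounded Hessian whose off-diagonal entries are all at most $-\kappa$;
  2. any two points of $\mathcal W_0$ that are not strictly ordered span a box contained in $\mathcal W$.

Finally, any two ordered pieces must be deck images of each other.

The definition and the results of this section are symmetric under time reversal. Fix a subsolution $u$.

### 4.1 Order

Let $\Sigma$ be an ordered piece. Let $\mathcal P$ be the set of lifts $(Z_s)_{s\le0}$ of backward orbits in $I(u)$ that stay in a small closed neighbourhood of $\Sigma$. The lifts are taken with the continuous extension of $\tilde g$, so that $(Z_s,Z_{s+1})\in\mathcal W_0$. The following is a quantitative form of Aubry's crossing argument.

**Lemma 2.** *Write $Z\preceq Y$ if $Z_s\le Y_s+Ce^{\kappa s}\mathbf 1$ for all $s\le0$. For suitable fixed $C,\kappa$, any $Z,Y\in\mathcal P$ satisfy $Z\preceq Y$ or $Y\preceq Z$. Moreover $\widetilde\Sigma$ is totally ordered, and $\tilde g$ preserves its order.*

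*Proof.* Put $\tilde u=u-w$ and $D_s=Z_s-Y_s$. With $\pm$ denoting positive and negative parts, let
$$m_s=|(D_s,D_{s+1})^+|\,|(D_s,D_{s+1})^-|,$$
$$\mathcal E_s=\tilde u(Z_s)+\tilde u(Y_s)-\tilde u(Z_s\vee Y_s)-\tilde u(Z_s\wedge Y_s).$$
We have
$$\mathcal E_{s+1}-\mathcal E_s\ge\kappa m_s,\qquad|\mathcal E_s|\le C|D_s^+||D_s^-|\le Cm_s. \tag{4.1}$$
For the first inequality, use calibration for $Z,Y$, use the subsolution inequality for $Z\vee Y$ and $Z\wedge Y$, and integrate the mixed derivatives of $G$ over the box. For the second, (W2) bounds $|\mathcal E_s|$ by both $C|D_s||D_s^+|$ and $C|D_s||D_s^-|$.

Since $\mathcal E_s$ is bounded, $\sum m_s<\infty$. Hence $\mathcal E_s\to0$ as $s\to-\infty$, and $\mathcal E_s\ge0$. Then $\mathcal E_{s+1}\ge(1+\kappa/C)\mathcal E_s$, so $m_s\le Ce^{\kappa s}$ uniformly.

If $Z_s,Y_s$ are comparable, then $\mathcal E_s=0$, so $m_{s'}=0$ for $s'<s$. Distinct lifted orbits never meet. The same order therefore holds at all earlier times.

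Suppose $Z_s,Y_s$ are incomparable and $s<0$. Subtracting the discrete Euler–Lagrange equations gives, for each coordinate $i$,
$$a_iD_{s,i}=\sum_{\substack{|s'-s|\le1\\(s',j)\ne(s,i)}}a_{i,s',j}D_{s',j},\qquad|a_i|\le C,\quad\kappa\le a_{i,s',j}\le C. \tag{4.2}$$
Each of $(D_{s-1},D_s)$ and $(D_s,D_{s+1})$ has a positive or a negative part of size at most $\eta=(m_{s-1}+m_s)^{1/2}$. If these parts have opposite signs, then $|D_s|\le2\eta$. If both are negative, say, apply (4.2) with $D_{s,i}<0$ to get $|D_s|\le C\eta$. This proves the first claim.

Static orbits can be shifted arbitrarily in time, so for them $m_s=0$. This proves the second claim. ∎

The map $X\mapsto\frac1n\sum X_i$ thus embeds $\widetilde\Sigma$ in $\mathbb R$, and $\tilde g$ extends to the lift of a circle homeomorphism. Let $\rho$ be its rotation number. We call $\Sigma$ a *circle* if the embedding is onto and $\rho$ is irrational. A circle is uniquely ergodic, hence a single static class.

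### 4.2 Quadratic growth

The next lemma is a form of Lorentz's rearrangement inequality [19].

**Lemma 3.** *Let $\gamma$ be a Lipschitz curve in $\mathbb R^k$ with $\kappa\le\gamma_i'\le C$. Let $\Theta$ be $C^1$ on a box spanned by two points of $\gamma$. Suppose each $\partial_i\Theta$ decreases at rate at least $\kappa$ in every variable other than the $i$-th. If $\Theta$ and $d\Theta$ vanish on $\gamma$, then $\Theta\ge\kappa'\operatorname{dist}(\cdot,\gamma)^2$ on the box, with $\kappa'=\kappa'(\kappa,C,k)>0$.*

*Proof.* Write $Z_i=\gamma_i(t_i)$, and let $t_-=\min t_i$, $t_+=\max t_i$. The path $Z\wedge\gamma(t)$ runs from $\gamma(t_-)$ to $Z$. At time $t$, each moving coordinate equals that of $\gamma(t)$. The other coordinates are smaller, one of them by at least $\kappa(t-t_-)$. So $\Theta$ increases along the path at rate at least $\kappa^3(t-t_-)$. Integrate. ∎

**Lemma 4.** *A well is a single fixed point. If $\Sigma$ is a well or a circle and $\Delta=\operatorname{dist}(\cdot,\Sigma)$, there is a function $\mathsf w=O(\Delta^2)$ such that, near the graph of $g|_\Sigma$,*
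$$A(x,y)-u(y)+u(x)\ge\kappa\big(\Delta(x)^2+\Delta(y)^2\big)+\mathsf w(y)-\mathsf w(x). \tag{4.3}$$
*Half-orbits in $I(u)$ that stay near $\Sigma$ converge to it at a uniform exponential rate.*

*Proof.* Let $\Sigma$ be a circle. For nearby static orbits, all terms on the right of (4.2) have one sign. So all $2n$ coordinates on the graph of $\tilde g$ are bi-Lipschitz increasing functions of $\sum X_i$. Define $w^0(X)=\sum_iw^0_i(X_i)$ by
$$(w^0_i)'(X_i)=\partial_i\tilde u(X),\qquad X\in\widetilde\Sigma.$$
By (W2), after adding a constant, $\mathsf w=w^0-\tilde u$ is $O(\Delta^2)$. Apply Lemma 3 to $G(X,X')-w^0(X')+w^0(X)$.

Let $\Sigma$ be a well, and let $\bar x$ be the barycentre of an invariant measure on it. Convexity gives $A(\bar x,\bar x)\le0$, while $A(x,x)\ge0$ for all $x$. So $\bar x$ is a static fixed point, and
$$A(x,y)-du(\bar x)(y-x)\ge\kappa(|x-\bar x|^2+|y-\bar x|^2).$$
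This is (4.3) on $O\times O$, with $\Delta=|\cdot-\bar x|$. Summing along an orbit in $\Sigma$ shows first that $\Delta\to0$ at both ends, and then that $\Delta\equiv0$.

In both cases, summing (4.3) along a calibrated backward orbit gives $\sum_{s'\le s}\Delta(z_{s'})^2\le C\Delta(z_s)^2$. This implies exponential decay. ∎

### 4.3 The ends of a continuum

Call two orbits *past-close* if $\sum_{s\le0}\operatorname{dist}(z_s,z_s')<\infty$. We identify points of $I(u)$ with their calibrated curves.

A continuum $\Gamma\subset I(u)$ is *thin in the past* if it splits into countably many classes of past-close orbits. It is *full in the past at $\Sigma$* if, for every static curve $x$ of $\Sigma$, there are $z\in\Gamma$ and an integer $|i|\le C$ with
$$\operatorname{dist}\big(x(t),z(t+iT)\big)\le Ce^{\kappa t},\qquad t\le0.$$
The constants must not depend on $x$.

**Lemma 5.** *Assume there are finitely many ergodic minimizing measures. Let $\Gamma\subset I(u)$ be a small continuum whose backward orbits stay in a sufficiently small neighbourhood of a piece $\Sigma$. Then either $\Gamma$ is thin in the past, or $\Sigma$ is a circle and $\Gamma$ is full in the past.*

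*Proof.* For a well, use Lemma 4. For an ordered piece, lift $\Gamma$ continuously into $\mathcal P$.

*Rational case, $\rho=j/k$.* Put $Z^{(i)}_s=Z_{s-ik}+ij\mathbf 1$. Comparison with static orbits shows that $Z_s-s\rho\mathbf 1$ is bounded. By Lemma 2, $Z^{(1)}-Z$ has one sign up to a summable error. Its partial sums telescope and are bounded, so it is summable. Hence $Z^{(i)}$ converges pointwise to a periodic static orbit $X$. There are countably many such lifted orbits.

If $X\preceq Z\preceq X$, then $Z$ is past-close to $X$. Suppose $Z,Y$ both have limit $X$, and $Z\not\preceq X$, $Y\not\preceq X$. For large $i$ we have $Y\not\preceq Z^{(i)}$, so $Z^{(i)}\preceq Y$. Likewise $Y^{(i)}\preceq Z$. Thus $Z-Y$ is summable. The other side of $X$ is symmetric, so $\Gamma$ is thin.

*Irrational case.* Let $\phi:\widetilde\Sigma\to\mathbb R$ be Poincaré's semiconjugacy to translation by $\rho$. It is monotone, onto and uniformly continuous. If static orbits satisfy $X\preceq Z\preceq X'$, then $\phi(X)\le\phi(X')$. So we can define
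$$\phi(Z)=\sup_{X\preceq Z}\phi(X)=\inf_{Z\preceq X}\phi(X).$$

Suppose $\phi$ equals a constant $\phi_0$ on $\Gamma$. Then $X^-\preceq Z\preceq X^+$ for all $Z\in\Gamma$, where $X^\pm$ are the extreme points of $\phi^{-1}(\phi_0)$ in $\widetilde\Sigma$. The order intervals $[X^-_s,X^+_s]$ are disjoint modulo $\mathbf 1$, so their lengths are summable. Hence $\Gamma$ is thin.

Suppose instead that $\phi$ takes values $\phi_1<\phi_2$ on $\Gamma$. Let $X$ be static with $\phi_1<\phi(X)<\phi_2$. The sets $\{Z\preceq X\}$ and $\{X\preceq Z\}$ are closed and nonempty, and they cover $\Gamma$. They therefore meet, so $X$ is exponentially shadowed by an element of $\Gamma$. Finitely many rotations of $(\phi_1,\phi_2)$ cover $\mathbb R/\mathbb Z$, so $\Gamma$ is full.

It remains to see that $\Sigma$ is then a circle. If its image in $\mathbb R/\mathbb Z$ had a gap, we could have chosen the neighbourhood so that $\frac1n\sum X_i$ omits the midpoint of the gap. For suitable $s\to-\infty$, the connected set $\tilde g^s\Gamma$ has points on both sides of a lift of this midpoint. This is a contradiction. ∎

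## 5. Generically, every tame class is passable

**Proposition 6.** *Every neighbourhood in $\mathscr X$ contains an $f$ with the following property: for every $\varepsilon>0$ for which §2.1 applies throughout that neighbourhood, every tame $c\in D_\varepsilon$ is passable.*

The main tool is a quantitative counterpart of the convexity argument of Bernard–Contreras [5]. The idea of comparing two exceptional parameter values also appears in [16].

**Lemma 7.** *Let $\Pi\subset[-1,1]^d$ be a box. Let $\mathcal F$ be a family of functions on $\Pi$, covered by $\mathcal N$ balls of radius $\eta$ in the supremum norm. Call $\mu\in\Pi$ exceptional if there are $F\in\mathcal F$ and a ball of radius $r$ in $\{|v|\le R\}$ all of whose points $v$ satisfy*
$$F(\mu')\ge F(\mu)+v\cdot(\mu'-\mu)-R|\mu'-\mu|^2-\eta\qquad\text{for all }\mu'\in\Pi. \tag{5.1}$$
*Then the exceptional set has outer measure at most $\mathcal N(C_dR\eta/r^2)^d$.*

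*Proof.* Adding $R|\mu|^2$ to all functions removes the quadratic term and keeps the slopes bounded by $C_dR$. Replace $F$ by the centre of its covering ball, and $\eta$ by $3\eta$.

Take two exceptional points $\mu,\mu'$ with the same function, whose balls of slopes have centres at most $r$ apart. Adding their inequalities gives $(v-v')\cdot(\mu'-\mu)\le6\eta$ for all $v,v'$ in the respective balls. Hence $|\mu-\mu'|\le6\eta/r$. So the exceptional set is covered by $\mathcal N(C_dR/r)^d$ sets of that diameter. ∎

*Proof of Proposition 6.* Fix $f^*$ in the neighbourhood. Let $W_k$ be the real Fourier monomials on $\mathbb T^{n+1}$. Take $f=f^*+\sum\mu_kW_k$, with the $\mu_k$ independent and uniform in $|\mu_k|\le r_0e^{-C\deg W_k}$. For $r_0$ small and $C$ large, every such $f$ lies in the neighbourhood. We show that almost every one works. Put $d=10n+10$.

We apply Lemma 7 to $d$ coordinates $\mu_{k_1},\dots,\mu_{k_d}$, freezing the others. In each application, $-F$ is the infimum of $\int(L-c\cdot\dot\gamma)$ over a class of curves or measures independent of $\mu$. By Taylor's formula, a curve $\gamma$ that is minimal up to $\eta$ gives (5.1) with
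$$v(\gamma)=\Big(\int_\gamma\Xi\,W_{k_j}\,dt\Big)_{j\le d}$$
and $R$ proportional to its duration. The slopes satisfying (5.1) form a convex set. So we need $d+1$ almost minimal curves whose vectors span a thick simplex.

We restrict $(\varepsilon,c)$ to a compact set. The exceptional events are then closed in the product of all the intervals, so Fubini's theorem applies. This compact set, the period $T$, and the constants and open sets below can all be chosen from countable lists. We therefore treat them as fixed.

**Step 1: finitely many ergodic minimizing measures.** Suppose there are $d+1$ of them on the base. They lie on a graph, so their projections to $\mathbb T^{n+1}$ are mutually singular. Their vectors therefore span a nondegenerate simplex for some $d$ monomials.

Apply Lemma 7 to $F=\alpha(c)$, with $r,R$ fixed and $\mathcal N\le C\eta^{-n-1}$. Letting $\eta\to0$ shows that this has probability zero. Each ergodic measure has finitely many ergodic lifts. So, almost surely, there are finitely many ergodic minimizing measures and static classes, for all $\varepsilon,c,T$.

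Now suppose that $c$ is tame and $\Gamma\subset I(u)\setminus\mathcal A$ is a continuum. By Baire's theorem on $\Gamma$, we may pass to a subcontinuum with the following property. All its orbits stay close to one piece before a common time, and close to one piece after a common time. Lemma 5 then applies at both ends.

Call curves *unrelated* if no deck transformation maps one to another. Each curve is related to only countably many. Consider finitely many unrelated curves $z^l\in\Gamma$. Their projections to $\mathbb T^{n+1}$ avoid the projected static curves and tend to them at both ends. They meet each other only at isolated times, since distinct orbits have distinct velocities at a meeting point. Hence there are smooth functions $\psi_l$ on $\mathbb T^{n+1}$, vanishing near the static curves, with
$$\int_{z^l}\Xi\,\psi_{l'}\,dt=\delta_{ll'}. \tag{5.2}$$

**Step 2: almost surely, no subcontinuum is thin at both ends.** Such a subcontinuum contains unrelated curves $z^0,\dots,z^d$ with
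$$\sum_{s\in\mathbb Z}\sum_l\operatorname{dist}(z^l_s,z^0_s)<\infty.$$
By (W2), the functionals
$$W\mapsto\int_{\mathbb R}\big[(\Xi W)(z^l)-(\Xi W)(z^0)\big]\,dt,\qquad1\le l\le d,$$
are continuous on $C^1$. By (5.2) they are independent, hence independent on the span of some $d$ monomials.

For every large $J$, choose $s_-\in[-2J,-J]$ and $s_+\in[J,2J]$ at which all the curves are within $C/J$ of $z^0$. Restrict them to $[s_-T,s_+T]$. Correct their first and last steps linearly so that they share the endpoints of $z^0$.

To first order, the change in action equals the change in the boundary values of $u$. By (W2), the corrected curves are therefore minimal up to $\eta=CJ^{-2}$. The differences of their vectors converge as $J\to\infty$, so their simplex contains a ball of fixed radius.

Let $-F$ be the minimal action with these endpoints and this duration. Then $R=CJ$. There are $O(J)$ durations, and $F$ is $CJ$-Lipschitz in the $3n+1$ parameters consisting of $\varepsilon$, $c$ and the endpoints. Thus $\mathcal N\le CJ^{9n+4}$. The probability is $O(J^{9n+4-d})$, which tends to zero. Since our $\mu$ is exceptional for all large $J$, it lies in a null set.

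**Step 3: the remaining case.** Choose $2d+1$ unrelated curves $z^l\in\Gamma$, functions as in (5.2), and small subcontinua $\Gamma^l\ni z^l$. By Step 2 and Lemma 5, each $\Gamma^l$ is full at a circle at one of its ends. After relabelling and possibly reversing time, $\Gamma^0,\dots,\Gamma^d$ are full in the past at a circle $S_0$.

All ordered pieces are now circles. So the static classes are circles and wells, and convergence to them is uniformly exponential by Lemma 4. In particular, if the $\Gamma^l$ were chosen small enough, (5.2) holds up to an arbitrarily small error for all curves in $\Gamma^l$.

Let $S_1$ be the forward limit class of $\Gamma$. If it is a well, use (W5) to continue by fixed heteroclinics through wells until a circle is reached. This gives classes $S_0,S_1,\dots,S_k$, where $S_k$ is a deck image of $S_0$. Iterating that deck transformation extends them to a periodic sequence $(S_i)$, with corresponding heteroclinics.

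Choose small neighbourhoods $O_i$ of $S_i$, depending only on the class. For large $J$ put $m=\lceil e^J\rceil$. Call a curve with chain $(x_s)_{-J\le s\le4kmJ+J}$ *admissible* if
$$x_s\in O_i\qquad\text{whenever }|s-4iJ|\le J,\quad0\le i\le km.$$
Let $-F$ be $1/m$ times the infimum of the action over admissible curves.

To compare admissible curves, replace $A(x,y)$ by $A(x,y)-u_*(y)+u_*(x)\ge0$. This changes differences of actions by $O(1)$. Now $A^\infty(S,S')$ is well defined, and it is the total action of any calibrated heteroclinic from $S$ to $S'$.

*Lower bound.* By (W6), after cutting off $\mathsf w$ and multiplying the right side by a small constant, (4.3) holds for all pairs, with $\Delta=\operatorname{dist}(\cdot,\mathcal A)$. By (W2) and (W4), both $A^\infty(x,S_i)$ and $A^\infty(S_i,x)$ are at most $C_1\Delta(x)^2$ on $O_i$.

Consider a stay $x_{-J},\dots,x_J$ in $O_i$. Let $\mathcal E_r$ be its action between $-r$ and $r$, and put $Q_r=\sum_{|s|\le r}\Delta(x_s)^2$ and $b_r=Q_r-Q_{r-1}$. Summing (4.3) gives $Q_r\le C(\mathcal E_r+b_r)$. Let
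$$\zeta=\min_{1\le r\le J}(C_1b_r-\mathcal E_r).$$
If $\zeta>0$, then $Q_r+\zeta\le C(Q_r-Q_{r-1})$ for every $r$. So $Q_r+\zeta$ grows geometrically while remaining bounded, and $\zeta\le Ce^{-\kappa J}$. In all cases there is an $r$ with
$$\mathcal E_r\ge A^\infty(x_{-r},S_i)+A^\infty(S_i,x_r)-Ce^{-\kappa J}.$$
Use this in every stay and apply the triangle inequality between consecutive stays. Every admissible curve then has action at least
$$\sum_{i<km}A^\infty(S_i,S_{i+1})-Cme^{-\kappa J}-C. \tag{5.3}$$

*Almost minimal curves.* Fix $l\le d$. We build an admissible curve $\gamma^l$ inductively. At step $4iJ$ it is within $Ce^{-\kappa J}$ of a static curve of $S_i$.

If $S_i$ is a circle, fullness provides a heteroclinic in the appropriate deck image of $\Gamma^l$ that is also $Ce^{-\kappa J}$-close to this static curve at step $4iJ$, and makes its transition at step $(4i+2)J+O(1)$. If $S_i$ is a well, a time shift of the fixed heteroclinic has the same properties. Join to it by a linear correction and follow it until step $4(i+1)J$. Use static curves for the first and last $J$ steps.

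Each junction costs $O(e^{-\kappa J})$. By (5.3), after division by $m$, the curve $\gamma^l$ is minimal up to $\eta=Ce^{-\kappa J}$.

*Thickness.* Each cycle of $k$ transitions uses $\Gamma^l$ once, and the fixed heteroclinics contribute equally for every $l$. So the matrix
$$\frac1m\Big(\int_{\gamma^l}\Xi\psi_{l'}\,dt-\int_{\gamma^0}\Xi\psi_{l'}\,dt\Big),\qquad1\le l,l'\le d,$$
is close to the identity. The $\psi_{l'}$ are smooth and a cycle lasts $O(J)$. This therefore remains true when their Fourier series are truncated at degree $\sqrt J$.

Expand the determinant multilinearly. Since the Fourier coefficients are summable, some $d$ monomials of degree at most $\sqrt J$ give a determinant bounded away from zero. The vectors $v(\gamma^l)/m$ have size $O(J)$, so their simplex contains a ball of radius $r\ge\kappa J^{-d}$.

Apply Lemma 7 with $R=CJ$ and $\mathcal N\le(CJ/\eta)^{n+1}$. There are polynomially many choices of monomials, and the corresponding $d$ coordinates have joint density at most $Ce^{C\sqrt J}$. The probability is at most
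$$CJ^Ce^{C\sqrt J}\eta^{\,d-n-1}\longrightarrow0.$$
Again $\mu$ lies in a null set. ∎

## 6. Model systems

A *model* is a Lagrangian $\frac12|\dot\xi|^2+P(\xi)-b\cdot\dot\xi$ on $M$. The metric is flat and identifies vectors with covectors. The smooth potential $P$ is periodic under a lattice $\Lambda\supset\mathbb Z^n$.

Let $\mathbf A$ be its normalized action for a time $\tau>0$. Static segments extend as minimizers, so they are unique minimizers without conjugate points. Hence $\mathbf A$ is smooth near the pairs of their endpoints.

Call the model *good* if it has finitely many static classes and, for some $\tau$, these are grouped into pieces of the following kinds:

* points $x$ at which $\operatorname{Hess}\mathbf A(x,x)$ is positive definite;
* sets with a chart, a function $w$ and a lift as in §4, such that the graph of the lift is strictly ordered and $\operatorname{Hess}G$ has negative off-diagonal entries on it.

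We also require that $\Lambda$ permute the pieces, transitively on those of the second kind, and that no piece be $\mathbb Z^n$-invariant. Below, the pieces are translates of a point or lie in disjoint tubes about the translates of a closed line. The symmetry requirements then hold because $n\ge2$.

We use the usual criterion. If a continuous closed form $dW$ of class $b$ satisfies $\frac12|dW|^2\le\alpha(b)+P$, then static curves follow $\nabla W$ and lie in the set where equality holds.

For a rational direction $a$, let $\varphi_a\ge0$ be a $\Lambda$-periodic trigonometric polynomial that is invariant along $a$, vanishes exactly on $\mathbb Ra+\Lambda$, and has positive definite transverse Hessian there.

### 6.1 Straight lines

**Lemma 8.** *In orthonormal coordinates $(x,y)$, let $P=U(x)+P_1(x,y)$. Suppose the closed line $y=0$ is a static class, $P_1\ge0$ near it, and $P_1=0$ on it. Suppose $\partial_y^2P_1>0$ on the line, except at finitely many points. Assume also that either*

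1. *$b$ is parallel to the line, which is traversed with speed $\sqrt{2(\alpha(b)+U)}>0$; or*
2. *$U=0$, $b=0$ and $P_1=P_1(y)$.*

*Then the line is a piece of the second kind for all large $\tau$.*

*Proof.* Subtracting an exact form turns the normalized Lagrangian into
$$\tfrac12\big(\dot x-\sqrt{2(\alpha(b)+U)}\big)^2+\tfrac12|\dot y|^2+P_1.$$
Let $\vartheta$ be time along the orbit in case 1, and $\vartheta=x$ in case 2. The static pairs are now critical points of the action, and its Hessian splits.

The longitudinal part is $(\delta\vartheta'-\delta\vartheta)^2/\int_0^\tau\dot x^{-2}dt$ in case 1, and $(\delta\vartheta'-\delta\vartheta)^2/\tau$ in case 2. In both cases the coefficient is $(k_0+o(1))/\tau$ for a constant $k_0>0$.

The transverse second variation is coercive. As $\tau\to\infty$, the transverse part therefore converges uniformly to $B^+(\vartheta)\delta y\cdot\delta y+B^-(\vartheta')\delta y'\cdot\delta y'$, where $B^\pm>0$ are the minima on half-lines.

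Adding $\frac14(B^--B^+)y\cdot y$ to $w$ replaces both matrices by their mean $B^0$. Put $\tilde y=(\tau B^0/2k_0)^{1/2}y$. Choose orthonormal coordinates $X$ in the $(\vartheta,\tilde y)$-space with $\vartheta=\sum X_i/\sqrt n$. Up to the factor $k_0/\tau$ and an error $o(1)$, the Hessian becomes
$$(\delta\vartheta'-\delta\vartheta)^2+2|\delta\tilde y|^2+2|\delta\tilde y'|^2=2|\delta X|^2+2|\delta X'|^2-(\delta\vartheta+\delta\vartheta')^2.$$
All its off-diagonal entries equal $-1/n$. The line is the diagonal, and the dynamics on it is a translation. Rescale so that its period is $\mathbf 1$. ∎

An **edge model** has $b=0$ and a potential invariant along $a$, whose minimum is attained exactly on one translate of $\mathbb Ra+\Lambda$, with positive definite transverse Hessian. It is good by case 2. Translations along $a$ preserve $\mathbf A$ and $w$, and act in the chart as translations along $\mathbf 1$.

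### 6.2 Corners and orthogonal crossings

Let $x$ be the orthonormal coordinate along $a$. We consider two situations:

* a *corner*, where $U=0$ and $\Phi=\varphi_a\varphi_{a'}$, with $a'$ not parallel to $a$;
* an *orthogonal crossing*, where $U=U(x)$ is $\Lambda$-periodic with minimum $0$, and $\Phi=\varphi_a$.

Choose a maximum point $\xi_0$ of $\Phi$ with $U(\xi_0)=0$. Let $\psi\ge0$ be a $\Lambda$-periodic trigonometric polynomial vanishing only on $\xi_0+\Lambda$, nondegenerately.

**Lemma 9.** *For each $\lambda>0$ and all small $\delta>0$, the model with*
$$P=U+\lambda^2\Phi\,(\psi-\delta)$$
*is good for every $b\in\mathbb Ra$. At a corner it is also good for every $b\in\mathbb Ra'$.*

*Proof.* Put $E_0=\lambda^2\delta\Phi(\xi_0)$. Then $P-U\ge-E_0$, with equality only on $\xi_0+\Lambda$, where $P''>0$.

Fix small concentric balls $B_1\Subset B_2$ about $\xi_0$, with $\Phi>0$ on $\overline{B_2}$. Let $\chi$ be a cutoff equal to $1$ on $B_1$ and supported in $B_2$. Let $w_E$ be the primitive of $\sqrt{2(E+U)}$ vanishing at $x(\xi_0)$. For $E\ge E_0$ put
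$$W=w_E-\chi\,(w_E-w_{E-E_0}),$$
with the correction repeated periodically. We check that $\frac12|dW|^2\le E+P$.

* On $B_1$, the left side is $E-E_0+U$.
* On $B_2\setminus B_1$, it is at most $E+U+C\sqrt{E_0}$, uniformly in $E$, because $0\le w_E'-w_{E-E_0}'\le2E_0/\sqrt E$. Here $P-U\ge\kappa$, with $\kappa$ independent of small $\delta$.
* Outside the translates of $B_2$, it is $E+U$, and $P\ge U$.

Equality holds only on $\xi_0+\Lambda$ and on $\{\Phi=0\}$. The lines $\mathbb Ra+\Lambda$ are calibrated periodic orbits, so the critical value is $E$. The only other complete curves of $\nabla W$ in the equality set are the points $\xi_0+\Lambda$, when $E=E_0$. By Lemma 8, the model is good for $b=[dW]$.

As $E$ runs over $[E_0,\infty)$, these classes fill a ray in $\mathbb Ra$. Reversibility gives the opposite ray. Between the rays use $t\,dW$, with $|t|<1$ and $E=E_0$. The Aubry set is then $\xi_0+\Lambda$. At a corner the same argument applies to $a'$. ∎

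### 6.3 Oblique crossings

Use orthonormal coordinates $(x,z)\in\mathbb R\times\mathbb R^{n-1}$. Let $U(x)$ be a trigonometric polynomial of period $\ell$ and minimum $0$, and suppose $x(\Lambda)\subset\ell\mathbb Z$. Let $a=\ell(1,\beta)$ have rational direction, where $\beta$ is a positive multiple of $\mathbf 1$ and $|\beta|\le1$.

Put $y=z-\beta x$ and $\varsigma=\ell|\beta|$. Suppose all nonzero vectors of the lattice $\Lambda'=y(\Lambda)$ are longer than $5r$.

**Lemma 10.** *Suppose $\varsigma/r$ is smaller than a constant depending only on $n$. Then one can choose $\varphi_a=\varphi(y)$ so that the following holds for $P=U+\lambda^2\varphi$ and every $\lambda>0$. There is a continuous curve $b(\nu)$, $\nu>0$, such that $b(\nu)-\nu a$ is bounded and tends to $0$ as $\nu\to\infty$. The model is good for each $\pm b(\nu)$, and on the segment $[-b_0,b_0]$ for each limit point $b_0$ of $b(\nu)$ as $\nu\to0$.*

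*Proof.* The constants $C$ in this proof depend only on $n$.

*The potential.* Take an even smooth $\Lambda'$-periodic function that equals $\frac12|y|^2-\frac1{4n}(\sum y_i)^2$ on $|y|\le2r$ and is at least $r^2/5$ outside the $r$-balls about $\Lambda'$. Let $\varphi$ be an even trigonometric polynomial $C^2$-close to it, with $\varphi(0)=0$.

Then $\varphi\ge r^2/6$ outside those balls. On $|y|\le r$ it agrees with a function $\hat\varphi$ on $\mathbb R^{n-1}$ whose Hessian is uniformly close to that of the quadratic form. In particular this Hessian has eigenvalues in $[\frac14,2]$, negative off-diagonal entries and positive row sums. So
$$\hat P(x,z)=U(x)+\lambda^2\hat\varphi(z-\beta x)$$
has uniformly negative mixed second derivatives on $\mathbb R^n$.

We need a maximum principle. Suppose $D\ge0$ solves $\ddot D=B(t)D$, where $B$ has negative off-diagonal entries. Then either $D\equiv0$ or all its coordinates are positive. Indeed, at a zero of $D_i$ we have $\ddot D_i\ge0$, which forces $D=0$ and then $\dot D=0$.

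*Periodic orbits.* Minimize $\int(\frac12|\dot\xi|^2+\hat P)$ over one period, among curves with $\xi(t+1/\nu)=\xi(t)+a$. The coordinatewise minimum and maximum of two minimizers are again minimizers. By the maximum principle, distinct minimizers are strictly ordered.

Applied to time translates, and then to $\dot\xi$, this shows that all coordinates of $\dot\xi$ are positive. The minimizer is also unique up to time translation, so it depends continuously on $\nu$. Let $E=\frac12|\dot\xi|^2-\hat P$ be its energy.

Monotonicity gives $\operatorname{osc}y\le C\varsigma$. Also $\ddot z=\lambda^2\nabla\hat\varphi(y)$ has mean zero. Hence $|y|\le C\varsigma$, and $\operatorname{osc}(\dot z_i^2)\le C\lambda^2\varsigma^2$. All the $\dot z_i$ have the same time average $\bar v$. With $m=\max_i\operatorname{osc}\dot z_i$, we obtain
$$m(m+\bar v)\le C\lambda^2\varsigma^2. \tag{6.1}$$

*A subsolution in the tube.* Define $w=w_0(x)+\sum w_i(z_i)$ by $w_0'=\dot x$ and $w_i'=\dot z_i$ along the orbit. The function
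$$\Theta=E+\hat P-\tfrac12|dw|^2$$
vanishes with its differential on the orbit and has the mixed derivatives of $\hat P$. By Lemma 3 it is positive elsewhere.

Write $\sum w_i=v\cdot z+\tilde w(z)$ with $\tilde w$ periodic and of mean zero. Then $|d\tilde w|\le Cm$ and $|\tilde w|\le C\varsigma m$. Conservation of energy and (6.1) give
$$\tfrac12(w_0')^2+\tfrac12|v|^2\le E+U+C\lambda^2\varsigma^2. \tag{6.2}$$

*A subsolution on the torus.* Take radial nonincreasing cutoffs $\chi_1,\chi_2$ in $y$. Let $\chi_1$ fall from $1$ to $0$ on $r/4\le|y|\le r/2$, and $\chi_2$ on $r/2\le|y|\le r$. With $\hat\beta=\beta/|\beta|$, put
$$W=w_0(x)+v\cdot z+\chi_2(y)\tilde w(z)+C_1m\,(1-\chi_1(y))\,\hat\beta\cdot y.$$
Repeat the terms containing $\chi_1,\chi_2$ in each translated tube. Then $dW$ is a closed $\Lambda$-periodic form. Let $b(\nu)$ be its class.

The last term contributes a nonpositive amount to $\partial_xW$. Where $d\chi_2\ne0$ this amount is $-C_1m|\beta|$, which for large $C_1$ dominates the contribution of $\chi_2\tilde w$. Thus
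$$w_0'-Cm\le\partial_xW\le w_0',\qquad|\partial_zW-v|\le Cm.$$
Since $w_0'>0$, (6.1) and (6.2) give $\frac12|dW|^2\le E+U+C\lambda^2\varsigma^2$. Outside the tubes $|y|<r/4$, this is less than $E+P$ by a margin independent of $\nu$, because $\varsigma/r$ is small. Inside them, $dW=dw$.

Hence $\alpha(b(\nu))=E$, and the Aubry set consists of the periodic orbit and its translates.

*Limits.* As $\nu\to\infty$, we have $m\to0$ by (6.1), and $\dot x^2$ has bounded oscillation. So $b(\nu)-\nu a\to0$. In general,
$$\max\big(0,\tfrac12|b(\nu)|^2-\max P\big)\le E\le\nu\,b(\nu)\cdot a.$$
So $b(\nu)$ stays bounded and $E\to0$ as $\nu\to0$.

The functions $(w_i')^2$ are uniformly Lipschitz. Along subsequences, $dW$ therefore converges uniformly to a subsolution of class $b_0$ at level $0$. Multiplying it by $t\in[-1,1]$ shows that $\alpha(tb_0)=0$. It also shows that the Aubry set lies in the tubes, within the zero set of the limit $\Theta\ge0$.

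This zero set is totally ordered, because $\Theta(X\vee Y)+\Theta(X\wedge Y)<\Theta(X)+\Theta(Y)$ for incomparable $X,Y$. Each tube contains static fixed points, so minimizing measures have zero rotation vector. They are therefore carried by $\{P=0\}$, which has finitely many components, each a point or a line. So there are finitely many static classes.

*Goodness.* In every case, the maximum principle shows that distinct static curves in a lifted tube are strictly ordered. For small $\tau$, the Hessian of $\mathbf A$ at a static pair is
$$\frac{|\delta\xi'-\delta\xi|^2}{\tau}+\int_0^\tau\hat P''\,\mathsf j\cdot\mathsf j\,dt+O(\tau^3),$$
where $\mathsf j$ interpolates linearly between $\delta\xi$ and $\delta\xi'$. All its off-diagonal entries are negative. A positive diagonal rescaling gives the required chart. ∎

## 7. Good models give tame classes

Let $\varepsilon_j\to0$ and $f_j\to f^*$, and suppose that
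$$\Psi_{0,f^*}=\sum_K\Psi_K(p)\,e^{2\pi iK\cdot(\theta,t)}$$
is a finite sum. Let $p_j\to p_\infty\in D$, $\omega_j=\nabla h(p_j)$, and $c_j=p_j+\sqrt{\varepsilon_j}\,b_j$ with $b_j\to b$. Assume each $K$ satisfies one of:

1. $K\cdot(\omega_j,1)=0$ for all $j$;
2. $|K\cdot(\omega_j,1)|/\sqrt{\varepsilon_j}\to\infty$;
3. $\Psi_K(p_\infty)=0$.

The *limit model* has class $b$, the metric dual to $h''(p_\infty)$, and potential
$$P(\xi)=-\sum_{K\text{ of type 1}}\Psi_K(p_\infty)\,e^{2\pi iK\cdot(\xi,0)}.$$

**Proposition 11.** *Let $\omega^*\in\mathbb Q^n$ and $\Lambda=\mathbb Z^n+\mathbb Z\omega^*$. Suppose either that $\omega_j=\omega^*$ and the limit model is good, or that $\omega_j\in\omega^*+\mathbb Ra$ and it is an edge model of direction $a$. Then $c_j$ is tame for all large $j$.*

*Proof.* We may pass to subsequences, and we drop the index on $\varepsilon$.

*Convergence of actions.* Put
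$$Q_j=-\sum_{K\text{ of type 2}}\frac{\Psi_K(p_\infty)\,e^{2\pi iK\cdot(\theta,t)}}{2\pi i\,K\cdot(\omega_j,1)}.$$
Then $\sqrt\varepsilon\,Q_j\to0$ in $C^3$. Substitute
$$\theta=\xi+\omega_jt,\qquad p=c_j+\sqrt\varepsilon\,\mathbf p+\varepsilon\,\partial_\theta Q_j,$$
and use $\sqrt\varepsilon\,t$ as time. Up to a constant, the new Hamiltonian is $\varepsilon^{-1}(H+\varepsilon\partial_tQ_j-\sqrt\varepsilon\,\omega_j\cdot\mathbf p)$. By Taylor's formula it converges to $\frac12|b+\mathbf p|^2-P(\xi)$ in $C^2_{\rm loc}(\xi,\mathbf p)$, uniformly in time. Its Hessian in $\mathbf p$ lies globally between two positive constants.

It follows that minimizers over a fixed rescaled time have bounded action and bounded velocity, and subconverge to minimizers of the model. So the minimal actions converge uniformly. The flows converge in $C^1$. By the inverse function theorem, the actions converge in $C^2$ near any pair joined by a unique minimizer without conjugate points.

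Take $\tau$ from the definition of goodness. Choose integers $T_j$ with $\sqrt\varepsilon\,T_j\to\tau$ and $T_j\omega^*\in2\mathbb Z^n$. We may assume that $T_j\omega_j\to R$ in $M$. Here $R=0$ in the first case, and $R$ is a translation along $a$ in the second. The normalized actions for the period $T_j$ satisfy
$$\mathsf B_j:=A/\sqrt\varepsilon\longrightarrow\mathsf B,\qquad\mathsf B(x,y)=\mathbf A(x,y-R).$$
There is no additive constant, because both costs have infimal mean zero on closed chains. The convergence is uniform, and is $C^2$ near the static pairs of $\mathsf B$.

The cost $\mathsf B$ has the same static classes as the model and the same properties required for goodness. In the edge case, this holds because $\mathsf B\ge0$ vanishes exactly on the pairs $(x,x+R)$ in the minimizing lines, and displacement along a line has quadratic cost.

*Location of the Aubry set.* This is an upper semicontinuity argument, as in [4]. Subtract from all costs the coboundary of a strict subsolution for $\mathsf B$. Fix a small $r>0$. Call a step *bad* if it is at distance at least $r$ from the static pairs of $\mathsf B$. For some $\kappa>0$ and all large $j$, a bad step has $\mathsf B_j$-cost at least $2\kappa$.

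A stretch with no bad step stays near one static class. We claim it costs at least $-\kappa$. Choose $r'\ll r$ so that, for large $j$, any two points $r'$-close to one class are joined by a chain of bounded length and cost at most $\kappa$.

For large $j$, a step with an endpoint at distance at least $r'$ from the Aubry set of $\mathsf B$ has positive cost. So we may discard the steps before the first and after the last visit to the $r'$-neighbourhood. The remainder can be closed at cost at most $\kappa$, and closed chains have nonnegative cost. This proves the claim.

A closed chain containing a bad step therefore costs at least $\kappa$. Every static pair of $\mathsf B_j$ lies on closed chains of arbitrarily small cost, and so do any two points in one static class. Hence static pairs of $\mathsf B_j$ are not bad, and each static class of $\mathsf B_j$ lies near a single class of $\mathsf B$.

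*Tameness.* Group the true static classes according to the nearby model piece. Uniform convexity and negativity of off-diagonal entries persist on fixed neighbourhoods, by $C^2$ convergence.

The limiting lifted graph is strictly ordered and compact modulo translation. Two points very near it that are not strictly ordered must therefore be close to each other. This gives the box condition.

Finally, by (2.1), a fixed deck transformation $(k,i)$ moves static points by $k+i\omega_j+O(\sqrt\varepsilon)$. So deck transformations permute the pieces as $\Lambda$ permutes the model pieces. This gives transitivity on ordered pieces, and at least two pieces. ∎

## 8. Proof of the theorems

**Proposition 12.** *A dense set of $f^*\in\mathscr X$ has the following property. There are a neighbourhood $\mathcal U$ of $f^*$, a number $\varepsilon_0>0$, and connected sets $\mathcal K_\varepsilon$, such that every $c\in\mathcal K_\varepsilon$ is tame whenever $f\in\mathcal U$ and $0<\varepsilon\le\varepsilon_0$. As $\varepsilon\to0$, the sets $\mathcal K_\varepsilon$ converge in Hausdorff distance to an arc in $D$ meeting every $U_i$.*

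*Proof.* Start from an arbitrary polynomial $f_0$. The nonzero harmonics $K$ of $\Psi_{0,f_0}$ determine finitely many hyperplanes $K\cdot(\omega,1)=0$.

*The arc.* Since $n\ge2$, the connected open set $\nabla h(D)$ contains a simple polygonal arc with rational vertices that meets every $\nabla h(U_i)$. We choose its vertices off the hyperplanes and make it cross them transversally, one at a time.

Consider a crossing point $\omega^*=\nabla h(p^*)$; it is rational. Use the metric dual to $h''(p^*)$, and put $\Lambda=\mathbb Z^n+\mathbb Z\omega^*$. The resonant harmonics there are multiples of one primitive vector $(k,k_0)$. So the resonant part of $\Psi_{0,f_0}$ at $p^*$ is $-U(x)$ plus a constant, where $\min U=0$ and $x$ is the orthonormal coordinate proportional to $k\cdot\xi$. Since $k\cdot\Lambda\subset\mathbb Z$, we have $x(\Lambda)\subset\ell\mathbb Z$ for a period $\ell$ of $U$.

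If the $x$-axis has rational direction, let $a$ point along it. This is an orthogonal crossing.

Otherwise, Dirichlet's theorem gives integer vectors $\mathbf a$, with $|\mathbf a|\to\infty$, whose distance to the axis tends to zero. Their slopes satisfy $0<|\beta|=o(1/|\mathbf a|)$. Points of $\Lambda$ outside $\mathbb R\mathbf a$ are at distance at least $\kappa/|\mathbf a|$ from that line. After rotating the $z$-coordinates, Lemma 10 therefore applies to one of these directions, which we call $a$. This is an oblique crossing.

Replace a short piece of the arc at each crossing by a simple zigzag with rational vertices, whose middle segment passes through $\omega^*$ in direction $a$. The *nodes* $\omega_i=\nabla h(p_i)$ are the endpoints, corners and crossings. The segments between consecutive nodes are the *edges*.

*The perturbation.* At each node define a trigonometric polynomial $P_i$, periodic under $\mathbb Z^n+\mathbb Z\omega_i$:

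| Node | $P_i$ |
|---|---|
| endpoint | $\varphi_a$ |
| corner or orthogonal crossing | $\Phi(\psi-\delta)$ from Lemma 9 |
| oblique crossing | $\varphi$ from Lemma 10 |

We regard $P_i(\theta-\omega_it)$ as a trigonometric polynomial on $\mathbb T^{n+1}$. Its harmonics lie in a finite set independent of $\delta$.

On an edge from $\omega_i$ to $\omega_{i+1}$ with direction $a$, average $P_i$ and $P_{i+1}$ over the two-torus generated by $(a,0)$ and $(\omega_i,1)$. For $\delta=0$, both averages are nonnegative and vanish exactly on that torus, with positive definite transverse Hessian. So their convex combinations are potentials of edge models. So are all $C^2$-nearby functions invariant under the torus.

*Mark* the nodes. On each edge, also mark the finitely many points where a harmonic $K$ of some $P_i$ with $K\cdot(a,0)\neq0$ resonates.

Consider the piecewise linear hat functions of the nodes on the arc. Approximate them uniformly by functions $\chi_i(p)$, each equal to $\Xi_0$ times a polynomial, that agree with them at all marked points. Put
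$$f^*=f_0-\lambda^2\sum_i\frac{\chi_i(p)}{\Xi_0(p)}\,P_i(\theta-\omega_it).$$
First choose the approximations accurate enough that the edge averages of $\sum\chi_iP_i$ are potentials of edge models for all small $\delta$. Next choose $\lambda$ small enough to make $f^*$ as close to $f_0$ as desired. Finally choose $\delta$ small enough for Lemma 9.

*The classes.* Let $\mathcal K_\varepsilon$ be the preimage of the arc under $\nabla h$, modified near each oblique crossing as follows. Displace the point with frequency $\omega^*\pm\sqrt\varepsilon\,\nu a$, $\nu>0$, by
$$\pm\sqrt\varepsilon\,\zeta\,(b(\nu)-\nu a).$$
Here $\zeta$ is a fixed continuous cutoff on the arc, equal to $1$ near $\omega^*$ and to $0$ near the adjacent nodes. Vectors are identified with covectors by the metric at $p^*$. Also add the segments $p^*+\sqrt\varepsilon\,[-b_0,b_0]$, for all limit points $b_0$ in Lemma 10. The resulting set is connected and within $O(\sqrt\varepsilon)$ of the original arc.

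*Verification.* If no $\mathcal U,\varepsilon_0$ existed, there would be $f_j\to f^*$, $\varepsilon_j\to0$ and nontame classes $c_j\in\mathcal K_{\varepsilon_j}$. After passing to a subsequence, one of two cases occurs.

In the first case, $(c_j-p_i)/\sqrt{\varepsilon_j}$ converges for some corner or crossing $p_i$. Use the constant base point $p_i$ in §7. The limit potential is $U+\lambda^2P_i$ plus a constant, with $U=0$ at a corner. The limit class is one of those in Lemma 9 or Lemma 10, so the model is good. Proposition 11 gives a contradiction.

In the second case, $c_j=p_j'+o(\sqrt{\varepsilon_j})$, where the frequencies $\omega_j'=\nabla h(p_j')$ lie on one edge and converge to some $\omega_\infty$. Their distance from corners and crossings, divided by $\sqrt{\varepsilon_j}$, tends to infinity. We check the types of the harmonics.

* If $K\cdot(a,0)=0$, its divisor is constant on the edge, so $K$ has type 1 or 2.
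* If $K\cdot(a,0)\ne0$, it has type 2 unless it resonates at $\omega_\infty$ and $\omega_\infty$ is neither a corner nor a crossing.
* In that remaining case $K$ is not a harmonic of $\Psi_{0,f_0}$, and $\omega_\infty$ is marked. Only the $P_i$ of the two adjacent nodes contribute there. A harmonic of such a $P_i$ that resonates both at $\omega_i$ and at $\omega_\infty\ne\omega_i$ has $K\cdot(a,0)=0$. So do all harmonics of $P_i$ at an endpoint. Hence our $K$ has coefficient zero at the limit point, and has type 3.

The harmonics of type 1 give the edge average, to which $f_0$ contributes only a constant. So the limit is an edge model, and Proposition 11 again gives a contradiction. ∎

*Proof of Theorems A and B.* Take $\mathcal U$, $\varepsilon_0$ and $\mathcal K_\varepsilon$ from Proposition 12. Shrink $\mathcal U$ and $\varepsilon_0$ so that §2.1 applies, $\mathcal K_\varepsilon\subset D_\varepsilon$, and $\mathcal K_\varepsilon$ contains points $c_i$ as in Proposition 1.

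By Propositions 6 and 1, for a dense set of $f\in\mathcal U$ the required orbit exists for every $\varepsilon\in(0,\varepsilon_0]$.

The existence of such an orbit segment is an open condition on $(\varepsilon,f)$. For each $j$, the set of $f\in\mathcal U$ for which it exists throughout the compact interval $[\varepsilon_0/j,\varepsilon_0]$ is therefore open and dense in $\mathcal U$. The intersection of these sets is residual in $\mathcal U$.

The neighbourhoods $\mathcal U$ cover an open dense subset of the separable space $\mathscr X$. So the conclusion holds on a residual set for the fixed data $k,D,U_1,\dots,U_m$. Intersecting over a countable family of data proves both theorems. ∎
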